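# Characters of simple modules and decomposition numbers in type $G(r,p,n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a closed formula for the composition multiplicities of standard modules in category $\mathcal O$ for the rational Cherednik algebra of $G(r,p,n)$. It expresses them through the known multiplicities for the groups $G(r/m,1,n/m)$, where $m\mid\gcd(p,n)$. For $n\ge3$ it holds for all parameters. It gives the characters of all simple modules in $\mathcal O$ and the decomposition matrices over $\mathbb C$ of the Hecke algebras of type $G(r,p,n)$, including type $D_n$ at roots of unity of even order. The main step is a twining theorem: the trace of a shift automorphism of order $m$ on a multiplicity space for $G(r,1,n)$ is a multiplicity for $G(r/m,1,n/m)$.

## 1. Introduction

### 1.1. Previous results

A basic problem about category $\mathcal O$ of a rational Cherednik algebra is to find the multiplicities of simple modules in standard modules. They determine the simple characters and, through the KZ functor, the decomposition matrix of the Hecke algebra [GGOR].

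For $G(r,1,n)$, Ariki [Ar] solved the Hecke algebra problem. Rouquier–Shan–Varagnolo–Vasserot [RSVV], Losev [Lo] and Webster [W1] solved the problem for $\mathcal O$, following Rouquier [Ro]. The answer is given by canonical bases of Fock spaces, or equivalently by parabolic Kazhdan–Lusztig polynomials.

For $G(r,p,n)$, Clifford theory suffices when $\gcd(p,n)=1$. Otherwise modules split on restriction from $G(r,1,n)$, and it gives only certain sums of multiplicities. The following was known.

- The simple Hecke modules were classified by Genet–Jacon [GJ] and by Hu. Wada [Wa] classified the blocks of $\mathcal O$ and of the Hecke algebra.
- Hu [Hu], in type $D$, and Hu–Mathas [HM], in general, determined the Hecke decomposition numbers in characteristic zero for *$(\varepsilon,q)$-separated* parameters. In type $D_n$ this condition says that $q^k\ne-1$ for $0<k<n$. It excludes every root of unity of even order at most $2n-2$.
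- Lai–Nakano–Xiang [LNX] recently described $\mathcal O$ in type $D$ by a Schur algebra, also assuming separation.
- Without separation, Hu–Mathas–Rostam [HMR] proved that the graded decomposition matrices are unitriangular. LePage–Webster [LW] constructed a graded lift of $\mathcal O$ whose simple modules form a dual canonical basis. This gives a recursive procedure for their characters. They note the lack of an interpretation like the Fock space for $p=1$.

I know of no earlier formula for the split multiplicities for general parameters. This paper gives one.

### 1.2. Notation

Let $\zeta=e^{2\pi i/r}$. The group $G(r,1,n)$ is generated by $S_n$ and diagonal elements $t_1,\dots,t_n$. It acts on variables $x_l$ with $t_k(x_l)=\zeta^{\delta_{kl}}x_l$, and dually on variables $y_l$. Put $s_{kl}^{(a)}=t_k^a(k\,l)t_k^{-a}$.

Fix $\kappa\in\mathbb C$ and complex numbers $h=(h_j)_{j\in\mathbb Z/r}$, and write $h(\zeta^j)=h_j$. The Cherednik algebra $H=H_{r,n}(\kappa,h)$ is the quotient of $\mathbb C\langle x,y\rangle\rtimes G(r,1,n)$ by $[x_k,x_l]=[y_k,y_l]=0$ and
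$$
[y_k,x_k]=1+h(t_k)-h(\zeta t_k)+\frac\kappa r\sum_{l\ne k}\sum_{a\in\mathbb Z/r}s_{kl}^{(a)},\qquad
[y_k,x_l]=-\frac\kappa r\sum_{a\in\mathbb Z/r}\zeta^as_{kl}^{(a)}\quad(k\ne l).
$$
The usual parameter attached to a transposition is $c=-\kappa/r$.

For an $r$-multipartition $\lambda=(\lambda^j)_{j\in\mathbb Z/r}$ of $n$, we use the following model of the irreducible representation of $G(r,1,n)$:
$$
E_\lambda=\bigoplus_f\ \bigotimes_{j\in\mathbb Z/r}\mathrm{Sp}^{\lambda^j}[f^{-1}(j)].\tag{1.1}
$$
Here $f:\{1,\dots,n\}\to\mathbb Z/r$ runs over the maps with $|f^{-1}(j)|=|\lambda^j|$. The space $\mathrm{Sp}^\nu[J]$ is the Specht module of $\mathrm{Sym}(J)$, functorial for bijections of $J$. The group $S_n$ acts by transport of structure, and $t_k$ acts on the summand $f$ by $\zeta^{f(k)}$. Let $\Delta(\lambda)=\mathbb C[x]\otimes E_\lambda$ be the standard module and $L(\lambda)$ its simple head.

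For $a\in\mathbb Z/r$ put $\lambda[a]^j=\lambda^{j-a}$. Define $\Theta_a:E_\lambda\to E_{\lambda[a]}$ by sending the summand $f$ to the summand $f+a$ and moving the $j$-th tensor factor to place $j+a$. Then $\Theta_a$ commutes with $S_n$, and
$$t_k\Theta_a=\zeta^a\Theta_at_k,\qquad \Theta_a\Theta_{a'}=\Theta_{a+a'}.$$
Suppose $h_{j+a}=h_j$ for all $j$. Then $t_k\mapsto\zeta^at_k$ defines an automorphism of $H$ fixing $x$, $y$ and $S_n$. So $\Theta_a$ extends to maps $\Delta(\lambda)\to\Delta(\lambda[a])$ and $L(\lambda)\to L(\lambda[a])$ that commute with $x$, $y$ and $S_n$.

Let $m\mid r$, put $\bar r=r/m$, and suppose $h$ has period $\bar r$. Call $\lambda$ *$m$-stable* if $\lambda[\bar r]=\lambda$. In that case $\lambda$ consists of $m$ copies of an $\bar r$-multipartition $\bar\lambda$ of $\bar n=n/m$. For $m$-stable $\lambda,\mu$ put
$$
d^{(m)}_{\lambda\mu}=[\Delta(\bar\lambda):L(\bar\mu)],\quad\text{computed for }\bar H=H_{\bar r,\bar n}(\kappa,h).
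$$
Let $\tilde d^{(m)}$ be the inverse matrix. Passing from $H$ to $\bar H$ replaces $c$ by $mc$. It replaces the Hecke parameters $q=e^{-2\pi i\kappa/r}$ and $Q_j=\zeta^je^{-2\pi ih_j/r}$ by their $m$-th powers.

### 1.3. New results

Consider the multiplicity space
$$M_{\lambda\mu}=\bigoplus_k\operatorname{Hom}_H\big(L(\mu),\operatorname{rad}^k\Delta(\lambda)/\operatorname{rad}^{k+1}\Delta(\lambda)\big).$$

**Theorem A (twining).** *Let $a\in\mathbb Z/r$ have order $m$, and suppose the shift by $a$ fixes $h$, $\lambda$ and $\mu$. Then the trace of $\phi\mapsto\Theta_a\phi\Theta_a^{-1}$ on $M_{\lambda\mu}$ equals $d^{(m)}_{\lambda\mu}$.*

Theorem 8.2 is a graded refinement.

Now let $p\mid r$ and suppose $h$ has period $r/p$. The subalgebra $H'\subset H$ generated by $x$, $y$ and $G(r,p,n)$ is the Cherednik algebra of $G(r,p,n)$. Every parameter arises in this way unless $n=2$ and $p$ is even. In that case the reflections $s_{12}^{(a)}$ form two conjugacy classes, and we treat only equal parameters on them.

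Let $C\subset\mathbb Z/r$ be the subgroup of order $p$. Write $C\lambda$ for the orbit of $\lambda$ and $C_\lambda$ for its stabilizer. For a character $\chi$ of $C_\lambda$, let $E_{\lambda,\chi}\subset E_\lambda$ be the $\chi$-eigenspace of the operators $\Theta_a$. By Clifford theory these are the irreducible representations of $G(r,p,n)$. The only coincidences are $E_{\lambda,\chi}\cong E_{\lambda[a],\chi}$ for $a\in C$. Let $\Delta(\lambda,\chi)$ and $L(\lambda,\chi)$ be the corresponding $H'$-modules.

**Theorem B.** *For all $\kappa$ and all $h$ of period $r/p$,*
$$
[\Delta(\lambda,\chi):L(\mu,\psi)]=\frac1{|C_\lambda|}\sum_{a\in C_\lambda\cap C_\mu}\frac{\psi(a)}{\chi(a)}\sum_{\nu\in C\mu}d^{(\operatorname{ord}a)}_{\lambda\nu}.\tag{1.2}
$$
*The simple characters are given by*
$$
[L(\mu,\psi)]=\frac1{|C_\mu|}\sum_{a\in C_\mu}\ \sum_{\lambda=\lambda[a]}\ \sum_{\chi\in\operatorname{Irr}C_\lambda}\frac{\chi(a)}{\psi(a)}\,\tilde d^{(\operatorname{ord}a)}_{\mu\lambda}\,[\Delta(\lambda,\chi)].\tag{1.3}
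$$

Let $\mathscr H$ be the Hecke algebra of $G(r,p,n)$ over $\mathbb C$ attached to $H'$. Up to rescaling the generators, all nonzero Hecke parameters occur, with the same proviso for $n=2$. Put $S(\lambda,\chi)=\mathrm{KZ}\,\Delta(\lambda,\chi)$ and $D(\mu,\psi)=\mathrm{KZ}\,L(\mu,\psi)$.

**Corollary C.** *The decomposition matrix of $\mathscr H$ consists of the columns of (1.2) with $D(\mu,\psi)\ne0$. These columns are determined by*
$$\dim D(\mu,\psi)=|C_\mu|^{-1}\sum_\lambda\tilde d^{(1)}_{\mu\lambda}\dim E_\lambda .$$

In type $D_n=G(2,2,n)$ with $n$ even, the bipartition $(\alpha,\alpha)$ splits into $\alpha^+$ and $\alpha^-$. The entries that Clifford theory leaves open are the following.

**Corollary D.** *For every $c\in\mathbb C$, all partitions $\alpha,\beta$ of $n/2$ and all signs $\epsilon,\epsilon'$,*
$$
[\Delta(\alpha^\epsilon):L(\beta^{\epsilon'})]_{D_n,\,c}=\tfrac12\Big([\Delta(\alpha,\alpha):L(\beta,\beta)]_{B_n,\,(c,0)}+\epsilon\epsilon'\,[\Delta(\alpha):L(\beta)]_{S_{n/2},\,2c}\Big).
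$$

For $c=1/e$, the last term is a decomposition number of the $q^2$-Schur algebra [Ro, RSVV, Lo]. For $q=-1$ it is $\delta_{\alpha\beta}$.

### 1.4. Method and credit

For $\kappa\ne0$ we grade the standard modules and find bases of suitable weight spaces that the shift permutes exactly. The fixed basis vectors correspond to a basis for $\bar H$, with degrees multiplied by $m$. The decomposition theorem and hard Lefschetz then force Theorem A, by the usual uniqueness argument for canonical bases.

The grading and the tableau bases are due to Webster [W1, W2], and the underlying weight theory to Dunkl–Opdam [DO] and Griffeth [Gr]. Sections 4–7 rederive what we need in a form that is visibly compatible with the shift, since an unnoticed sign would change the answer. Taking traces of diagram automorphisms goes back to Jantzen and Lusztig [Lu]; see also [FSS]. Twining characters were also used in [HM]. The comparison between $H$ and $\bar H$ for arbitrary parameters is new.

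## 2. Theorem A implies the other results

Let $E$ be a representation of $G(r,1,n)$ or of $G(r,p,n)$. Let $J(E)\subset\mathbb C[x]\otimes E$ consist of the vectors $f$ such that every element of $\mathbb C[y]f$ has zero constant term. If $E$ is irreducible, $J(E)$ is the maximal proper submodule. Also $J$ commutes with direct sums. Hence the $\chi$-eigenspaces of $C_\lambda$ on $\Delta(\lambda)$ and $L(\lambda)$ are $\Delta(\lambda,\chi)$ and $L(\lambda,\chi)$.

For an $H'$-module $M$ in $\mathcal O$ with an automorphism $\Theta$ of finite order, put
$$[M]_\Theta=\sum_z z\,[\ker(\Theta-z)]\in K_0(\mathcal O)\otimes\mathbb C.$$
This class is additive along $\Theta$-stable filtrations. It vanishes if $\Theta$ cyclically permutes $k>1$ direct summands of $M$, because $\Theta$ is then conjugate to $e^{2\pi i/k}\Theta$.

Let $a\in C_\lambda$ have order $m$. In each radical layer of the $H$-module $\Delta(\lambda)$, the operator $\Theta_a$ carries the $L(\nu)$-isotypic component to the $L(\nu[a])$-isotypic component. So only the $\nu$ with $\nu[a]=\nu$ contribute to $[\Delta(\lambda)]_{\Theta_a}$, and Theorem A gives
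$$
\sum_\chi\chi(a)[\Delta(\lambda,\chi)]=\sum_{\nu=\nu[a]}d^{(m)}_{\lambda\nu}\sum_{\psi}\psi(a)[L(\nu,\psi)].
$$
Fourier inversion on $C_\lambda$ gives (1.2). Inverting $d^{(m)}$ first, and then applying Fourier inversion on $C_\mu$, gives (1.3). Corollary D is the case $r=p=2$, $h=0$.

For Corollary C we use the following facts from [GGOR, §5]; see also [Wa, §2].

- KZ is exact.
- The nonzero $D(\mu,\psi)$ are the simple $\mathscr H$-modules, without repetition.
- The class of $S(\lambda,\chi)$ is the specialization of the generic irreducible module labelled by $E_{\lambda,\chi}$.
- $\dim\mathrm{KZ}(M)$ is the rank of $M$ over $\mathbb C[x]$.

Finally, $t_1$ normalizes $\mathbb C[x]$ and permutes the summands $L(\mu,\psi)$ of $L(\mu)$ transitively. So these summands have equal rank, which gives the dimension formula. ∎

It suffices to prove Theorem A for $a=\bar r$. The traces for the other elements of order $m$ are Galois conjugates of this one, and $d^{(m)}_{\lambda\mu}$ is an integer. From now on $\Theta=\Theta_{\bar r}$.

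## 3. The case $\kappa=0$

Here $H=H_{r,1}^{\otimes n}\rtimes S_n$. The standard $H_{r,1}$-module $\Delta_j=\mathbb C[x]e_j$ satisfies
$$yx^ae_j=(a+h_j-h_{j+a})x^{a-1}e_j.$$
Write $j\to k$ if there is an integer $a\ge0$ with $k\equiv j+a$ and $h_k=h_j+a$. Then $\Delta_j$ is uniserial, and its composition factors are the simple modules $L_k$ with $j\to k$, each occurring once.

For vector spaces $F=(F_j)_{j\in\mathbb Z/r}$, let $\mathbb S_\lambda(F)=\bigotimes_j\mathbb S_{\lambda^j}(F_j)$ be the product of Schur functors. Schur–Weyl duality and Clifford theory for wreath products give
$$
\Big(\bigoplus_j\Delta_j\otimes F_j\Big)^{\otimes n}=\bigoplus_\lambda\Delta(\lambda)\otimes\mathbb S_\lambda(F),\qquad
\Big(\bigoplus_jL_j\otimes F_j\Big)^{\otimes n}=\bigoplus_\lambda L(\lambda)\otimes\mathbb S_\lambda(F).
$$
Filter each $\Delta_j$ by its radical series. The associated graded of the first module is then $\bigoplus_\mu L(\mu)\otimes\mathbb S_\mu(F')$, where $F'_k=\bigoplus_{j\to k}F_j$.

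Take all $F_j=\mathbb C^n$, and take $g_j\in GL(F_j)$ with $g_{j+\bar r}=g_j$. Consider the $n$-th tensor power of the operator
$$x^ae_j\otimes f\mapsto x^ae_{j+\bar r}\otimes g_jf.$$
It preserves the filtration. On an $m$-stable summand $\Delta(\lambda)\otimes\mathbb S_\lambda(F)$, it is the tensor product of $\Theta$ with an operator that applies $g$ and cyclically permutes tensor factors. The latter has trace
$$s_{\bar\lambda}(g^m)=\prod_{j\in\mathbb Z/\bar r}\operatorname{tr}\big(g_j^m\mid\mathbb S_{\lambda^j}(F_j)\big).$$
The same description applies to $L(\mu)\otimes\mathbb S_\mu(F')$.

By Schreier refinement, the trace on the multiplicity space of $L(\mu)$ can be computed from any stable filtration with semisimple layers. Writing $t_{\lambda\mu}$ for the trace in Theorem A, we obtain
$$
\sum_{\lambda\ m\text{-stable}}t_{\lambda\mu}\,s_{\bar\lambda}(g^m)=\prod_{k=0}^{\bar r-1}\operatorname{tr}\big(g^m\mid\mathbb S_{\mu^k}(F'_k)\big).\tag{3.1}
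$$
The summands of $F'_k$ are the $F_{k-a}$, indexed by the integers $a\ge0$ with $h_{k-a}=h_k-a$. This description is the same for $H$ and $\bar H$. Apply (3.1) to $\bar H$, with the trivial shift and with $g^m$ in place of $g$. It shows that the right side of (3.1) also equals $\sum_\lambda d^{(m)}_{\lambda\mu}s_{\bar\lambda}(g^m)$. The functions $g\mapsto s_{\bar\lambda}(g^m)$ are linearly independent, so $t_{\lambda\mu}=d^{(m)}_{\lambda\mu}$. ∎

**For the rest of the paper, $\kappa\ne0$.**

## 4. Weights

### 4.1. The affine symmetric group

Let $\widehat S$ be the group of bijections $w$ of $\mathbb Z$ with $w(k+n)=w(k)+n$. It contains $S_n=\langle s_1,\dots,s_{n-1}\rangle$ and $\pi:k\mapsto k+1$. We call $s_1,\dots,s_{n-1},\pi,\pi^{-1}$ the *generators*.

Let $\operatorname{Inv}(w)$ be the set of pairs $\{k,l\}$ whose order $w$ reverses, modulo simultaneous translation by $n$. Let $\operatorname{Cut}(w)$ be the set of $k\in\mathbb Z$ such that exactly one of $k$ and $w(k)$ is positive. Put
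$$\operatorname{Sep}(w)=\operatorname{Inv}(w)\sqcup\operatorname{Cut}(w),\qquad |w|=\#\operatorname{Sep}(w).$$
The set $\operatorname{Sep}(w'w)$ is the symmetric difference of $\operatorname{Sep}(w)$ and $w^{-1}\operatorname{Sep}(w')$. So $|w'w|\le|w'|+|w|$, with equality if and only if $\operatorname{Sep}(w)\subset\operatorname{Sep}(w'w)$.

The generators have length one. Every $w\ne1$ has a generator $g$ with $\operatorname{Sep}(g)\subset\operatorname{Sep}(w)$: take $s_k$ if $w(k)>w(k+1)$, take $\pi^{-1}$ if $w(1)\le0$, and take $\pi$ if $w(n)>n$. Hence $w$ is a product of $|w|$ generators.

Let $X=\mathbb C\times\mathbb Z/r$ and $\delta=(1,1)\in X$. Identify $\kappa$ with $(\kappa,0)$. Put $o_j=(h_j,j)$ and $\Omega=\{o_j:j\in\mathbb Z/r\}$.

A *weight* is an element $\gamma\in X^n$, which we extend to a sequence $(\gamma_k)_{k\in\mathbb Z}$ by $\gamma_{k+n}=\gamma_k-\delta$. The group $\widehat S$ acts on weights by $(w\gamma)_k=\gamma_{w^{-1}(k)}$.

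### 4.2. The Dunkl–Opdam subalgebra

In $H$, put $\tau_k=(k\ k{+}1)$ and $\varpi_k=\frac1r\sum_at_k^at_{k+1}^{-a}$, and define
$$
u_k=x_ky_k+h(t_k)+\frac\kappa r\sum_{l<k}\sum_as^{(a)}_{kl},\qquad
\Phi=x_1\tau_1\cdots\tau_{n-1},\qquad\Psi=\tau_{n-1}\cdots\tau_1y_1.
$$
The $u_k$ and $t_k$ commute [DO]. By the PBW theorem they generate a copy $U$ of the ring of regular functions on $X^n$. If $\gamma_k=(z,j)$, then $u_k(\gamma)=z$ and $t_k(\gamma)=\zeta^j$.

The algebra $H$ is generated by $U$, the $\tau_k$, $\Phi$ and $\Psi$. Put $\alpha_k=u_{k+1}-u_k$. In our conventions, the standard relations of [Gr] and [W2, §2] read as follows, for $f\in U$:
$$
\begin{gathered}
\tau_kf=(s_kf)\tau_k+\kappa\varpi_k\frac{f-s_kf}{\alpha_k},\\
\Phi f=(\pi f)\Phi,\qquad\Psi f=(\pi^{-1}f)\Psi,\qquad\Phi\Psi=u_1-h(t_1).
\end{gathered}\tag{4.1}
$$
Let $K$ be the total ring of fractions of $U$, and let $\mathcal D=K\rtimes\widehat S$.

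**Lemma 4.1** (cf. [W2]). *There is an embedding $H\subset\mathcal D$, equal to the identity on $U$, with*
$$\tau_k=s_k+\kappa\varpi_k\alpha_k^{-1}(1-s_k),\qquad\Phi=(u_1-h(t_1))\pi,\qquad\Psi=\pi^{-1}.$$

*Proof.* Induce to $H$ the character of $\mathbb C[y]\rtimes S_n$ that sends every $y_k$ and every permutation to $1$. The induced module is $\mathbb C[x]\otimes\mathbb C[t]$. The vector $u^at^b\cdot1$ is a nonzero multiple of $x^at^b$ plus terms of lower degree in $x$. So the module is free of rank one over $U$. The generator is fixed by the $\tau_k$ and by $\Psi$, so (4.1) forces the stated formulas for the action on $U$.

This action is faithful. Indeed, inverting the discriminant in $\mathbb C[x]$ turns $H$ into the skew group ring of differential operators on the regular locus [GGOR, §5], which is simple. So every nonzero two-sided ideal of $H$ meets $\mathbb C[x]\setminus\{0\}$, whereas our module is free over $\mathbb C[x]$.

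Finally, an element of $\mathcal D$ that kills $U$ is zero, by linear independence of distinct field embeddings. ∎

A *weight module* is an $H$-module $M=\bigoplus_\gamma M_\gamma$ that is the direct sum of finite-dimensional generalized eigenspaces for $U$. Since $U$ preserves polynomial degree, all subquotients of standard modules are weight modules.

## 5. A convolution category

### 5.1. Definition

Let $I=X/\mathbb Z\delta$ and fix an $\widehat S$-orbit of weights. For $i\in I$, let $n_i$ be the number of $k\in\{1,\dots,n\}$ with $\gamma_k\in i$. It depends only on the orbit. Each point of the class $i$ occurs exactly $n_i$ times in the sequence $(\gamma_k)_{k\in\mathbb Z}$.

Let $V_i$ have basis $e_{i,1},\dots,e_{i,n_i}$, and put
$$
G=\prod_iGL(V_i),\qquad\mathbf N=\bigoplus_i\operatorname{Hom}(V_i,V_{i+\kappa})\oplus\bigoplus_{j\in\mathbb Z/r}V_{o_j+\mathbb Z\delta}.
$$
Let $B\subset G$ be the Borel subgroup preserving each span $\langle e_{i,a},\dots,e_{i,n_i}\rangle$. Let $\mathsf W=\prod_i S_{n_i}$ be the Weyl group, with length function $\ell$ and Bruhat order $\le$. Let $\xi_{i,a}$ be the weight of $e_{i,a}$ under the diagonal torus. Put $P=\mathbb C[\xi_{i,a}]$, with $\deg\xi_{i,a}=2$.

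Given $\gamma$ and $k\in\mathbb Z$, write $e_k^\gamma=e_{i,a}$ and $\xi_k^\gamma=\xi_{i,a}$ if $\gamma_k\in i$ and $k$ is the $a$-th smallest index at which the value $\gamma_k$ occurs. These depend only on $k$ modulo $n$. We drop the superscript when it is clear.

For $w\in\widehat S$, define $[w]=[w]_\gamma\in\mathsf W$ by $e_k^\gamma\mapsto e_{w(k)}^{w\gamma}$. This assignment respects composition. For fixed $\gamma,\gamma'$ in the orbit, it is a bijection $\{w:w\gamma=\gamma'\}\to\mathsf W$.

The space $\mathbf N$ has a basis consisting of

- the matrix units $e_k^\gamma\mapsto e_l^\gamma$, for pairs $(k,l)$ with $\gamma_l=\gamma_k+\kappa$, modulo simultaneous translation by $n$;
- the vectors $e_l^\gamma$ in the $j$-th summand of the second sum, for $j\in\mathbb Z/r$ and $l\in\mathbb Z$ with $\gamma_l=o_j$.

Let $\mathbf N_\gamma$ be spanned by the matrix units with $k<l$ and the vectors with $l>0$. It is $B$-stable. Put
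$$
Y_\gamma=G\times_B\mathbf N_\gamma,\qquad\mathcal B(\gamma',\gamma)=H^G_*(Y_{\gamma'}\times_{\mathbf N}Y_\gamma),
$$
using equivariant Borel–Moore homology with complex coefficients.

Convolution makes these spaces the morphism spaces of a category $\mathcal B$ whose objects are the weights. There are no nonzero morphisms between different orbits. Convolution also lets $\mathcal B(\gamma',\gamma)$ act by maps from $H^G_*(Y_\gamma)=P$ to $H^G_*(Y_{\gamma'})=P$. The diagonal gives an inclusion $P\subset\mathcal B(\gamma,\gamma)$.

Let $\mathcal L_\gamma$ be the direct image of $\mathbb C[\dim Y_\gamma]$ under the projective map $Y_\gamma\to\mathbf N$. We use the standard isomorphism
$$\mathcal B(\gamma',\gamma)\cong\operatorname{Ext}_G^*(\mathcal L_\gamma,\mathcal L_{\gamma'}),\tag{5.1}$$
which takes convolution to composition. See [CG, §8.6], and [VV, Sa] for the equivariant setting. This isomorphism grades $\mathcal B$. The class of a $G$-stable closed subvariety of dimension $d$ has degree $\dim Y_\gamma+\dim Y_{\gamma'}-2d$.

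### 5.2. A basis

Let $\gamma'=w\gamma$. Let $Z_w$ be the part of $Y_{\gamma'}\times_{\mathbf N}Y_\gamma$ lying over the $G$-orbit of $(B,[w]B)$ in $(G/B)^2$. It is a vector bundle over this orbit, with fibre $\mathbf N_{\gamma'}\cap[w]\mathbf N_\gamma$. Let $b_w=b_w^\gamma$ be the class of its closure. Counting basis vectors gives
$$
\begin{aligned}
\deg b_w={}&\#\{\{k,l\}\in\operatorname{Inv}(w):\gamma_k-\gamma_l=\pm\kappa\}
-2\,\#\{\{k,l\}\in\operatorname{Inv}(w):\gamma_k=\gamma_l\}\\
&+\#\{k\in\operatorname{Cut}(w):\gamma_k\in\Omega\}.
\end{aligned}\tag{5.2}
$$
The second set in (5.2) has $\ell([w])$ elements.

Call $w$ *neutral at $\gamma$* if all three sets in (5.2) are empty. Then $[w]=1$ and $\mathbf N_{w\gamma}=\mathbf N_\gamma$, and $b_w$ is the class of the diagonal. So $b_w$ is an isomorphism of degree zero.

**Lemma 5.1.** *The $b_w$ with $w\gamma=\gamma'$ form a basis of $\mathcal B(\gamma',\gamma)$ as a left and as a right $P$-module. The action on $P$ is faithful. As an operator, $b_w$ is $[w]c_w$ plus a combination of the elements below $[w]$ with rational coefficients, where*
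$$
c_w=\prod_{\substack{k\le0<w(k)\\ \gamma_k\in\Omega}}\xi_k\ \cdot\prod_{\substack{k<l,\ w(k)>w(l)\\ \gamma_k=\gamma_l+\kappa}}(\xi_k-\xi_l)\ \cdot\prod_{\substack{k<l,\ w(k)>w(l)\\ \gamma_k=\gamma_l}}(\xi_k-\xi_l)^{-1}
$$
*and pairs are taken modulo translation by $n$.*

*If $\gamma_k=\gamma_{k+1}$, then $b_{s_k}=(\xi_{k+1}-\xi_k)^{-1}([s_k]-1)$. For a generator $g$ in all other cases, $[g]=1$ and $b_g=c_g$.*

*Proof.* The $Z_w$ filter the fibre product according to Bruhat order. The equivariant homology of each is even and free of rank one over $P$ on either side. This gives the basis.

By torus localization, $b_w$ acts as a rational combination of the elements $\le[w]$. The top coefficient is computed on the smooth open piece $Z_w$. Written to the left of $[w]$, it is the ratio of Euler classes
$$\operatorname{eu}\big(\mathbf N_{\gamma'}/(\mathbf N_{\gamma'}\cap[w]\mathbf N_\gamma)\big)\Big/\operatorname{eu}\big(\mathfrak b/(\mathfrak b\cap[w]\mathfrak b)\big),\qquad \mathfrak b=\operatorname{Lie}B.$$
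Listing the weights shows that this ratio is $[w](c_w)$.

Zero weights do not affect the computation. They come from pairs with $k\equiv l \pmod n$, and for such pairs $l-k$ is determined by $\kappa$. So the zero weight space of $\mathbf N$ either lies in every $\mathbf N_\gamma$ or meets each of them trivially. In particular $c_w\ne0$, and triangularity gives faithfulness.

If $\gamma_k=\gamma_{k+1}$, then $[s_k]$ is a simple reflection and $\mathbf N_\gamma$ is stable under the corresponding minimal parabolic subgroup. So $b_{s_k}$ is push-pull along a $\mathbb P^1$-bundle, which is the stated divided difference. In every other case a generator preserves the order of equal entries, so $[g]=1$. ∎

Let $\mathcal B_{\le N}$ be the span of the $b_wP$ with $|w|\le N$.

**Lemma 5.2.**

1. *If $z\gamma=w\gamma$ and $[z]<[w]$, then $|z|<|w|$. If moreover $w\in S_n$, then $z\in S_n$.*
2. *$\mathcal B_{\le N'}\mathcal B_{\le N}\subset\mathcal B_{\le N'+N}$.*
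3. *If $|w'w|=|w'|+|w|$, then $b_{w'}b_w-b_{w'w}$ is a $P$-combination of the $b_z$ with $[z]<[w'w]$.*
4. *$\mathcal B$ is generated by $P$ and the $b_g$ for generators $g$. For $w\in S_n$, the element $b_w$ is generated by $P$ and the $b_{s_k}$.*

*Proof.* (1) Write $w$ as a product of $|w|$ generators and apply them successively to $\gamma$. The letters $g$ with $[g]\ne1$ are those that exchange two equal entries, and they fix the current weight. There are $\ell([w])$ of them, so they give a reduced word for $[w]$. Deleting some of them gives a word for $[z]$. Deleting the same letters from the word for $w$ gives an element that sends $\gamma$ to $w\gamma$ and has image $[z]$. That element is $z$. If $w\in S_n$, the word involves only the $s_k$.

(2) By (1) and Lemma 5.1, $\mathcal B_{\le N}$ consists of the elements whose operators involve only the $[w]$ with $|w|\le N$. Now use subadditivity of length.

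(3) Here $\operatorname{Sep}(w'w)=\operatorname{Sep}(w)\sqcup w^{-1}\operatorname{Sep}(w')$. So the lengths of $[w']$ and $[w]$ add, and $c_{w'w}=[w]^{-1}(c_{w'})\,c_w$. The two operators therefore have the same top term, and their other terms lie below $[w'w]$.

(4) This follows from (1) and (3) by induction on $|w|$. ∎

### 5.3. Positivity and symmetry

Put
$$\eta=\sum_i\sum_{a<a'}(\xi_{i,a'}-\xi_{i,a})\in P.$$

**Lemma 5.3.** *Let $M$ be a graded $\mathcal B$-module supported on one orbit, with all $M_\gamma$ finite-dimensional. Then its radical filtration is graded.*

*Suppose also that its head $L$ is simple, and that some nonzero $L_\gamma$ is concentrated in degree $0$. Then:*

1. *For all $\gamma$ and $d\ge0$, the map $\eta^d:L_\gamma^{-d}\to L_\gamma^d$ is bijective. We call a simple module with this property **balanced**.*
2. *Every graded composition factor of $\operatorname{rad}M$ is a balanced simple module with its degrees raised by a strictly positive integer.*

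*Proof.* Only finitely many subspaces $\mathbf N_\gamma$ occur. By the decomposition theorem [BBD, BL],
$$\mathcal L_\gamma\cong\bigoplus_{\mathcal F}V_{\mathcal F,\gamma}\otimes\mathcal F,$$
where $\mathcal F$ runs over a finite set of simple equivariant perverse sheaves and the $V_{\mathcal F,\gamma}$ are graded vector spaces.

By (5.1), the part of $\mathcal B$ on our orbit is graded Morita equivalent to $A=\bigoplus_{\mathcal F,\mathcal F'}\operatorname{Ext}^*_G(\mathcal F,\mathcal F')$. This algebra is nonnegatively graded, and $A_0$ is a product of copies of $\mathbb C$. So the radical of a finite-dimensional graded $A$-module is its product with $A_{>0}$. The simple $A$-modules placed in degree zero correspond to the $\mathcal B$-modules $(V_{\mathcal F,\gamma})_\gamma$.

Up to sign, $\eta$ is the first Chern class of the anticanonical bundle of $G/B$, whose pullback is relatively ample for $Y_\gamma\to\mathbf N$. By the relative hard Lefschetz theorem [BBD], the modules $(V_{\mathcal F,\gamma})_\gamma$ are balanced. The head $L$ is a grading shift of one of them, and the hypothesis forces the shift to be zero. Thus the $A$-module corresponding to $M$ is generated in degree zero, and its radical lies in positive degrees. ∎

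## 6. Weight modules are $\mathcal B$-modules

Let $M$ be a weight module. For each generator $g$, define $\varphi_g:M_\gamma\to M_{g\gamma}$ by
$$
\varphi_{\pi^{-1}}=\Psi,\qquad
\varphi_\pi=\begin{cases}\Phi&\text{if }\gamma_0\in\Omega,\\(u_1-h(t_1))^{-1}\Phi&\text{otherwise,}\end{cases}
$$
$$
\varphi_{s_k}=\begin{cases}
\tau_k&\text{if }t_k(\gamma)\ne t_{k+1}(\gamma),\\
(\alpha_k-\kappa)^{-1}(\tau_k-1)&\text{if }\gamma_k=\gamma_{k+1},\\
\alpha_k\tau_k-\kappa&\text{if }\gamma_k=\gamma_{k+1}+\kappa,\\
(\alpha_k-\kappa)^{-1}(\alpha_k\tau_k-\kappa)&\text{otherwise.}
\end{cases}
$$
By (4.1) these maps have the stated targets. Each function that we invert is nonzero at $g\gamma$.

**Proposition 6.1.** *Every weight module $M$ is a $\mathcal B$-module in which $b_g$ acts by $\varphi_g$, and $\xi_k^\gamma$ acts on $M_\gamma$ by $u_k-u_k(\gamma)$ for $1\le k\le n$. Submodules and homomorphisms are the same over $H$ and over $\mathcal B$.*

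*Proof.* We first compare the formulas. Where $\varpi_k=0$, Lemma 4.1 gives $\tau_k=s_k$. Where $\varpi_k=1$, it gives
$$\alpha_k\tau_k-\kappa=(\alpha_k-\kappa)s_k,\qquad\tau_k-1=(\alpha_k-\kappa)\alpha_k^{-1}(s_k-1).$$
Use $\xi_k^\gamma=u_k-u_k(\gamma)$ as local coordinates at each weight $\gamma$. In these coordinates, $w\in\widehat S$ acts as $[w]$. So $\varphi_g$, computed through Lemma 4.1, becomes exactly the operator $b_g$ of Lemma 5.1.

By Lemma 5.2(4), it remains to show that every relation among these operators holds on $M$. We use a completion argument in the style of [DFO].

Let $\widehat U_\gamma$ be the completion of $U$ at $\gamma$, with maximal ideal $\mathfrak m_\gamma$. Put $\widehat U=\prod_{\gamma'}\widehat U_{\gamma'}$. By flatness,
$$Q:=H\otimes_U\widehat U_\gamma\ \subset\ \mathcal D\otimes_U\widehat U_\gamma=\bigoplus_ww\otimes(K\otimes_U\widehat U_\gamma).$$
The left action of $U$ on the summand $w$ extends to $\widehat U_{w\gamma}$. So $\widehat U$ acts on the right-hand side.

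This action preserves $Q$. To see this, let $z=\sum_w z_w\in Q$ and $f\in\widehat U$. Choose $f_N\in U$ agreeing with $f$ to order $N$ at the finitely many weights $w\gamma$ with $z_w\ne0$. Then $f_Nz\to fz$ in the $\mathfrak m_\gamma$-adic topology of the finitely generated module $\bigoplus_w z_w\widehat U_\gamma$. The submodule $Uz\widehat U_\gamma\subset Q$ is closed, so it contains $fz$. By the Artin–Rees lemma, the convergence also holds in the adic topology of this submodule.

For $e\in M_\gamma$, define $\mathrm{ev}:Q\to M$ by $a\otimes f\mapsto afe$. This map is $H$-linear and kills $Q\mathfrak m_\gamma^N$ for large $N$. Choose the $f_N$ above so that they also approximate $f$ at the weights occurring in $\mathrm{ev}(z)$. Then for large $N$,
$$\mathrm{ev}(fz)=\mathrm{ev}(f_Nz)=f_N\,\mathrm{ev}(z)=f\,\mathrm{ev}(z).$$
So $\mathrm{ev}$ is $\widehat U$-linear, and it commutes with all the $\varphi_g$.

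Now take a linear combination of composites of the $\varphi_g$ and the $\xi$'s, going from $\gamma$ to $\gamma'$. Let $\sum_w[w]f_w$ be the corresponding operator in $\mathcal B$. By the first paragraph, the combination sends $1\otimes1\in Q$ to $\sum_w w\otimes f_w$. If the operator vanishes, then all $f_w$ vanish. Applying $\mathrm{ev}$ shows that the combination kills $e$. Hence $M$ is a $\mathcal B$-module.

Finally, the formulas for $\varphi_g$ can be solved for $\tau_k$, $\Phi$ and $\Psi$ on each weight space, and power series in the $\xi$'s act there as polynomials. So the two actions have the same submodules and homomorphisms. ∎

## 7. Graded standard modules

On the summand $f$ of (1.1), the element $u_k$ acts as $h_{f(k)}$ plus $\kappa$ times a Jucys–Murphy element. By Young's seminormal form, $E_\lambda$ has a basis of $U$-eigenvectors $\mathbf e_T$ indexed by the standard tableaux $T$ of shape $\lambda$. If $k$ lies in row $a$ and column $b$ of component $j$ of $T$, then the weight $\gamma^T$ of $\mathbf e_T$ has
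$$\gamma_k^T=o_j+(b-a)\kappa.$$
Since $\kappa\ne0$, this weight determines both $\lambda$ and $T$.

Two boxes of one component that lie on equal or adjacent diagonals are filled in the same order in every standard tableau. Therefore:
$$\text{if $z\in S_n$, and $T$ and $zT$ are both standard, then $z$ is neutral at $\gamma^T$.}\tag{7.1}$$

Call $w\in\widehat S$ *$T$-standard* if the filling $wT$ has positive entries that increase along rows and columns.

**Proposition 7.1.** *The module $\Delta(\lambda)$ is a graded $\mathcal B$-module with $E_\lambda$ in degree zero. For any fixed standard tableau $T$ of shape $\lambda$, the vectors $b_w\mathbf e_T$ with $w$ $T$-standard form a basis.*

*Proof.* Let $\widetilde\Delta$ be the $\mathcal B$-module generated by symbols $\mathbf e_{T'}$ of weight $\gamma^{T'}$ and degree zero, one for each standard tableau $T'$ of shape $\lambda$, with relations
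$$\xi_{i,a}\mathbf e_{T'}=0,\qquad b_{\pi^{-1}}\mathbf e_{T'}=0,\qquad b_{s_k}\mathbf e_{T'}=\varphi_{s_k}(\mathbf e_{T'}).$$
The last right-hand side is computed in $E_\lambda$.

These relations are homogeneous. Suppose $\varphi_{s_k}(\mathbf e_{T'})\ne0$. Then $s_k\gamma^{T'}=z\gamma^{T'}$ for some $z\in S_n$ with $zT'$ standard, and $z$ is neutral by (7.1). Consecutive entries of a standard tableau never share a diagonal, so $[s_k]=1=[z]$. Thus $s_k=z$, and $\deg b_{s_k}=0$.

By Proposition 6.1, $\widetilde\Delta$ surjects onto $\Delta(\lambda)$. The span of its generators is a copy of $E_\lambda$. By Lemma 5.2(4), this span is stable under all $b_z$ with $z\in S_n$. By (7.1), $\mathbf e_T$ alone generates $\widetilde\Delta$. Hence the vectors $b_w\mathbf e_T$, for $w\in\widehat S$, span $\widetilde\Delta$.

We claim that if $w$ is not $T$-standard, then $b_w\mathbf e_T\in\mathcal B_{\le|w|-1}\mathbf e_T$. Write $w=w_1z$, with $z\in S_n$ and $w_1(1)<\dots<w_1(n)$. Then $|w|=|w_1|+|z|$. By Lemma 5.2 it suffices to prove the claim for $b_{w_1}b_z\mathbf e_T$. Since $w$ is not $T$-standard, one of the following holds.

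- *$w_1(1)\le0$.* Then $|w_1|=|w_1\pi|+1$. Modulo shorter terms our vector is $b_{w_1\pi}b_{\pi^{-1}}b_z\mathbf e_T$. This is zero because $b_z\mathbf e_T\in E_\lambda$.
- *$zT$ is not standard.* We may assume $b_z\mathbf e_T\ne0$. Then $z\gamma^T=z'\gamma^T$ for some $z'\in S_n$ with $z'T$ standard. By (7.1), $b_z\mathbf e_T$ is a multiple of $b_{z'}\mathbf e_T$, and $[z']=1$. Since $z\ne z'$, we have $[z']<[z]$. So $|z'|<|z|$ by Lemma 5.2(1).

This proves the claim. By induction on length, the $b_w\mathbf e_T$ with $w$ $T$-standard span $\widetilde\Delta$.

It remains to count. By (4.1), the element $\mathrm{eu}=\sum_k u_k$ commutes with the group and satisfies $[\mathrm{eu},x_l]=x_l$. It follows that the image of $b_w\mathbf e_T$ lies in $\mathbb C[x]_N\otimes E_\lambda$, where $N=\frac1n\sum_{k=1}^n(w(k)-k)$.

An element $w_1$ with $0<w_1(1)<\dots<w_1(n)$ amounts to a choice of one positive integer in each residue class modulo $n$. So the number of $T$-standard $w$ with a given $N$ is $\dim\mathbb C[x]_N\cdot\dim E_\lambda$. The spanning set therefore maps to a basis of $\Delta(\lambda)$, and $\widetilde\Delta\cong\Delta(\lambda)$. ∎

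Give $L(\lambda)$ the quotient grading. Lemma 5.3 applies to $\Delta(\lambda)$. It shows that $L(\lambda)$ is balanced and that the spaces $M_{\lambda\mu}$ are graded. It also shows that $M_{\lambda\mu}$ lies in strictly positive degrees when $\mu\ne\lambda$.

Let $\mathrm{eu}_\lambda$ be the scalar by which $\mathrm{eu}$ acts on $E_\lambda$. Write $\lambda\prec\mu$ if $\mathrm{eu}_\mu-\mathrm{eu}_\lambda$ is a positive integer. Every composition factor of $\operatorname{rad}\Delta(\lambda)$ is some $L(\mu)$ with $\lambda\prec\mu$. So the matrix of graded dimensions
$$d_{\lambda\mu}(v)=\dim_vM_{\lambda\mu}$$
is unitriangular, with off-diagonal entries in $v\mathbb Z[v]$.

Let $T$ have shape $\mu$. Then $\gamma^T$ is a weight of $L(\mu)$, and it is a weight of another $L(\lambda)$ only if $\lambda\prec\mu$. Consequently:
$$\text{the functions $\gamma\mapsto\dim_vL(\mu)_\gamma$ are linearly independent over $\mathbb C(v)$.}\tag{7.2}$$

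## 8. Proof of the twining theorem

Assume that $h$ has period $\bar r=r/m$ and that $n=m\bar n$. Bars denote the objects of Sections 4–7 for $\bar H$. Put $\theta=(0,\bar r)\in X$. Then $\bar X=X/\langle\theta\rangle$, and $\Omega$ is the full preimage of $\bar\Omega$.

### 8.1. The shift on weight spaces

Write $\gamma+\theta$ for the weight $(\gamma_k+\theta)_k$. The relabelling $e_{i,a}\mapsto e_{i+\theta,a}$ identifies the data $G,B,\mathbf N,\mathbf N_\gamma$ for $\gamma$ with the corresponding data for $\gamma+\theta$. It defines a graded automorphism of $\mathcal B$ with
$$b_w^\gamma\mapsto b_w^{\gamma+\theta},\qquad\xi_k^\gamma\mapsto\xi_k^{\gamma+\theta},\qquad\eta\mapsto\eta.$$

Let $\lambda$ be $m$-stable, and let $M$ be $\Delta(\lambda)$ or $L(\lambda)$. The operator $\Theta$ commutes with $u_k$, $h(t_1)$, $\tau_k$, $\Phi$ and $\Psi$, and it maps $M_\gamma$ to $M_{\gamma+\theta}$. The case distinctions defining $\varphi_g$ are the same for $\gamma$ and $\gamma+\theta$. So $\Theta$ commutes with the $\varphi_g$, and Lemma 5.2(4) gives
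$$\Theta\,b_w^\gamma=b_w^{\gamma+\theta}\,\Theta,\qquad\Theta\eta=\eta\Theta.\tag{8.1}$$
Since $\Theta$ preserves $E_\lambda$, it preserves the grading.

Divide $\mathbb Z$ into the *packets* $\{m(K-1)+1,\dots,mK\}$, for $K\in\mathbb Z$. Let $\rho\in S_n\subset\widehat S$ rotate each packet by $k\mapsto k+1$, sending its last element to its first.

Call $\gamma$ *symmetric* if $\gamma_{\rho(k)}=\gamma_k+\theta$ for all $k$. Equivalently, $\rho(\gamma+\theta)=\gamma$. The entries in the $K$-th packet of a symmetric weight form one coset $\bar\gamma_K\in\bar X$. This defines a weight $\bar\gamma$ for $\bar H$, and every weight for $\bar H$ arises in this way.

Let $\gamma$ be symmetric. The entries within a packet have distinct coordinates in $\mathbb Z/r$. So $\rho$ is neutral at $\gamma+\theta$. It is a product of neutral transpositions $s_k$, and for each of them $\varphi_{s_k}=\tau_k$. Hence the group element $\rho\in H$ acts on $M_{\gamma+\theta}$ as the diagonal class $b_\rho$.

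We obtain an operator
$$R=\rho\Theta:M_\gamma\to M_\gamma$$
of degree zero, which commutes with $\eta$. If $\gamma$ and $w\gamma$ are both symmetric, then
$$R\,b_w^\gamma=b^\gamma_{\rho w\rho^{-1}}\,R.\tag{8.2}$$
Indeed, neutrality of $\rho$ at both ends shows that $b_w^{\gamma+\theta}$ and $b^\gamma_{\rho w\rho^{-1}}$ are the class of the same subvariety of the same fibre product. So (8.2) follows from (8.1).

Write $\operatorname{tr}_v$ for the graded trace.

### 8.2. Traces on standard modules

**Proposition 8.1.** *For every $m$-stable $\lambda$ and every symmetric $\gamma$,*
$$\operatorname{tr}_v\big(R\mid\Delta(\lambda)_\gamma\big)=\dim_{v^m}\Delta(\bar\lambda)_{\bar\gamma}.$$

*Proof.* Choose a standard tableau $\bar T$ of shape $\bar\lambda$. Suppose $K$ occupies a box in component $j$ of $\bar T$, where $0\le j<\bar r$. Put the elements of the $K$-th packet, in order, into the corresponding boxes of the components $j,j+\bar r,\dots,j+(m-1)\bar r$ of $\lambda$. This defines a standard tableau $T$. Its weight $\gamma^T$ is symmetric and reduces to $\gamma^{\bar T}$.

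In the model (1.1), $\mathbf e_T$ is a tensor product of seminormal vectors, one for each component. The permutation $\rho$ maps the entries of component $j$ of $T$ to those of component $j+\bar r$, preserving their order. Choose the seminormal vectors to correspond under these bijections. Then $R$ permutes equal tensor factors, so $R\mathbf e_T=\mathbf e_T$.

By Proposition 7.1, $\Delta(\lambda)_\gamma$ has the basis $b_w\mathbf e_T$, where $w$ is $T$-standard and $w\gamma^T=\gamma$. By (8.2),
$$R\,b_w\mathbf e_T=b_{\rho w\rho^{-1}}\mathbf e_T.$$

We check that $\rho w\rho^{-1}$ is again $T$-standard. The filling $w\rho^{-1}T$ is $wT$ with its components shifted, so it is positive and increasing. Since $\gamma$ is symmetric, the entries in any one component of $wT$ lie in different packets. Applying $\rho$ therefore changes neither their order nor their positivity.

So $R$ permutes the basis. Its graded trace is $\sum v^{\deg b_w}$, summed over the $T$-standard $w$ that commute with $\rho$ and satisfy $w\gamma^T=\gamma$.

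An element $w$ commuting with $\rho$ permutes the packets. It thus induces an element $\bar w$ of the affine symmetric group of rank $\bar n$. This gives a bijection
$$\{w:\ w\rho=\rho w,\ w\gamma^T=\gamma\}\longrightarrow\{\bar w:\ \bar w\gamma^{\bar T}=\bar\gamma\}.$$
For the inverse, given $k$ in packet $K$, let $w(k)$ be the unique $l$ in packet $\bar w(K)$ with $\gamma_l=\gamma^T_k$. Positivity of an entry depends only on its packet, and so does the order of two entries in one component. Hence $w$ is $T$-standard if and only if $\bar w$ is $\bar T$-standard.

It remains to compare degrees using (5.2). Fix $\epsilon\in\{0,\kappa,-\kappa\}$. A pair $k<l$ with $\gamma^T_k-\gamma^T_l=\epsilon$ lies in distinct packets $K<L$, and $\gamma^{\bar T}_K-\gamma^{\bar T}_L=\epsilon$. Conversely, each such pair $K<L$ comes from exactly $m$ pairs $k<l$. The element $w$ inverts these pairs exactly when $\bar w$ inverts $\{K,L\}$.

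In the same way, each $K\in\operatorname{Cut}(\bar w)$ with $\gamma^{\bar T}_K\in\bar\Omega$ corresponds to exactly $m$ elements $k\in\operatorname{Cut}(w)$ with $\gamma^T_k\in\Omega$. Thus
$$\deg b_w=m\deg b_{\bar w}.$$
Proposition 7.1 for $\bar H$ now gives the result. ∎

### 8.3. Traces on multiplicity spaces

For $m$-stable $\lambda$ and $\mu$, let $t_{\lambda\mu}(v)$ be the graded trace of $\phi\mapsto\Theta\phi\Theta^{-1}$ on $M_{\lambda\mu}$. Let $\bar d(v)$ be the graded multiplicity matrix of $\bar H$.

**Theorem 8.2.** *For all $m$-stable $\lambda,\mu$ and all symmetric $\gamma$,*
$$t_{\lambda\mu}(v)=\bar d_{\bar\lambda\bar\mu}(v^m),\qquad\operatorname{tr}_v\big(R\mid L(\mu)_\gamma\big)=\dim_{v^m}L(\bar\mu)_{\bar\gamma}.$$

*Proof.* Define two matrices, with rows indexed by the $m$-stable $\mu$ and columns by the symmetric $\gamma$:
$$\mathbf L_{\mu\gamma}=\operatorname{tr}_v(R\mid L(\mu)_\gamma),\qquad\bar{\mathbf L}_{\mu\gamma}=\dim_{v^m}L(\bar\mu)_{\bar\gamma}.$$
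Simple modules are balanced, and $R$ commutes with $\eta$. So both matrices are invariant under $v\mapsto v^{-1}$. By (7.2) for $\bar H$, the rows of $\bar{\mathbf L}$ are linearly independent over $\mathbb C(v)$.

Compute the trace of $R$ on $\Delta(\lambda)_\gamma$ along the radical filtration. In each layer, $\rho\in H$ preserves the isotypic components, while $\Theta$ carries the $\mu$-component to the $\mu[\bar r]$-component. So only the $m$-stable $\mu$ contribute, and each contributes $t_{\lambda\mu}(v)\mathbf L_{\mu\gamma}$. Proposition 8.1 therefore says that
$$t(v)\,\mathbf L=\bar d(v^m)\,\bar{\mathbf L}.$$

By Section 7, each of $t(v)$ and $\bar d(v^m)$ is unitriangular, with off-diagonal entries in $v\mathbb C[v]$. Hence
$$Z(v)=t(v)^{-1}\bar d(v^m)$$
has entries in $\mathbb C[v]$, and $Z(0)=1$.

We have $\mathbf L=Z(v)\bar{\mathbf L}$. Replacing $v$ by $v^{-1}$ gives $\mathbf L=Z(v^{-1})\bar{\mathbf L}$. By linear independence, $Z(v)=Z(v^{-1})$. So $Z$ is constant, and therefore $Z=1$. This proves both identities. ∎

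Setting $v=1$ proves Theorem A for $\kappa\ne0$. Together with Sections 2 and 3, this completes the proofs of Theorems A and B and of Corollaries C and D.

**Remark.** The numbers $d^{(m)}_{\lambda\mu}$ can be computed from this paper for every parameter. For $\kappa=0$ they are given by (3.1) and the Littlewood–Richardson rule. For $\kappa\ne0$, formula (5.2) and Proposition 7.1 give the graded standard characters. By the argument just used, $d(v)$ is the unique unitriangular polynomial matrix with $d(0)=1$ whose inverse turns them into characters invariant under $v\mapsto v^{-1}$.
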